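\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\mon}{\mathfrak{m}}
\newcommand{\hs}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\numberwithin{equation}{section}

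\title{Isometry invariant valuations on polytopes without continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that an isometry invariant valuation on spherical polytopes is a linear combination of the spherical intrinsic volumes as soon as it is measurable, bounded on some open set, or nonnegative. More generally, it suffices to have a lower bound that is sublinear in the number of flags, and an example built from the dilogarithm shows that a linear bound does not suffice. Our methods extend to hyperbolic and Euclidean space. In the Euclidean case they settle the locally bounded and the nonnegative case of a problem of McMullen and Schneider.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The intrinsic volumes $V_0,\dots,V_n$ of a convex body can be read off from the volume of its parallel sets, and they are defined in each of the space forms $\S^n$, $\R^n$ and $\Hy^n$. In Euclidean space, their place in integral geometry is explained by the following theorem of Hadwiger.

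\begin{theorem}[\cite{Had}]
A valuation on convex bodies in $\R^n$ that is continuous in the Hausdorff metric and invariant under proper rigid motions is a linear combination of $V_0,\dots,V_n$.
\end{theorem}

Recall that a real function $\mu$ is a valuation if $\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)$ whenever these sets belong to its domain, where $\mu(\emptyset)=0$. Dehn's invariants show that some regularity is needed for such a classification, and one would like to know how little is enough.

The spherical version of Hadwiger's theorem was obtained only recently, for continuous valuations on polytopes by Knoerr \cite{KnS} and, independently, for convex bodies by Wang and Wu \cite{WW}. Knoerr also treated continuous valuations on hyperbolic polytopes \cite{KnH} and Borel measurable valuations on Euclidean polytopes \cite{KnE}. Monotone valuations were classified by Lotz \cite{LoM} and Fu \cite{Fu}. Lotz \cite{LoO} gave another spherical proof, whose vanishing step needs only integrability on orthoschemes. Under the additional assumption that they vanish on lower dimensional sets, nonnegative valuations on the sphere had been classified by Schneider \cite[Theorem 6.2]{Sch78}. For locally bounded or nonnegative valuations on Euclidean polytopes, the question goes back to \cite[Problem 15.4]{MS} and is recorded as open in \cite{KnE}.

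Let $X$ be one of $\S^n,\R^n,\Hy^n$, $n\ge1$, and let $\calP(X)$ be the space of nonempty convex polytopes in $X$ with the Hausdorff metric. Spherical polytopes are required to lie in an open hemisphere. We call a valuation \emph{invariant} if it is invariant under the orientation preserving isometries of $X$. Let $\fl(P)$ be the number of flags of $P$, that is, of maximal chains of nonempty faces. We consider the following conditions on $\mu:\calP(X)\to\R$. In the last three, $B$ is some ball, however small, and $\omega:\mathbb N\to[0,\infty)$ is some function with $\omega(N)/N\to0$.
\begin{itemize}
\item[(M)] For every $k$ and every $k$-dimensional flat $L$, the value of $\mu$ on a $k$-simplex in $L$ is a Lebesgue measurable function of the vertices.
\item[(O)] $\mu$ is bounded on some nonempty open subset of $\calP(X)$.
\item[(G)] $|\mu(P)|\le\omega(\fl(P))$ for all polytopes $P\subset B$.
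\item[(G$_-$)] $\mu(P)\ge-\omega(\fl(P))$ for all polytopes $P\subset B$.
\item[(L)] $\mu$ is bounded from below on the polytopes $P\subset B$.
\end{itemize}
Linear combinations of intrinsic volumes satisfy all of them. Our main result is the converse on the sphere.

\begin{maintheorem}\label{thm:A}
Let $\mu:\calP(\S^n)\to\R$ be an $\SO(n+1)$-invariant valuation that satisfies one of \textup{(M)}, \textup{(O)}, \textup{(G$_-$)}. Then $\mu$ is a linear combination of the spherical intrinsic volumes.
\end{maintheorem}

Thus the continuity assumption in \cite[Theorem A]{KnS} may be replaced by continuity at a single polytope, by measurability, or by nonnegativity. In the other two geometries we obtain the following.

\begin{maintheorem}\label{thm:B}
An invariant valuation on $\calP(\Hy^n)$ that satisfies one of \textup{(M)}, \textup{(O)}, \textup{(G)} is a linear combination of the intrinsic volumes. The same holds for an invariant valuation on $\calP(\R^n)$ that satisfies one of \textup{(M)}, \textup{(O)}, \textup{(G)}, \textup{(L)}.
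\end{maintheorem}

This answers the locally bounded and the nonnegative case of \cite[Problem 15.4]{MS}. The Euclidean statement for (M) is essentially the theorem of \cite{KnE}. We do not know whether (L) is sufficient in hyperbolic space. Our third result shows that the growth rate in (G) and (G$_-$) is optimal in the curved geometries, and that boundedness on all simplices is not enough.

\begin{maintheorem}\label{thm:C}
Let $X$ be $\S^n$ or $\Hy^n$ with $n\ge3$. There is a valuation $\mu:\calP(X)\to\R$, invariant under all isometries, that satisfies $|\mu(P)|\le\fl(P)$ for all $P$ and is not a linear combination of the intrinsic volumes.
\end{maintheorem}

We now describe the proofs. As usual, it is enough to characterize the volume among \emph{simple} valuations, which vanish on lower dimensional polytopes. A simple valuation defines a cocycle on oriented simplices. Averaging the cocycle identity over one vertex is the method of \cite{WW}, and the cancellation of the resulting terms by reflections appears in \cite{LoM,LoO}. In Section \ref{sec:meas} we localize this argument to obtain a mean value property. Together with a signed flag decomposition, it shows that a measurable cocycle is smooth.

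The main step is to derive measurability from a bound (Section \ref{sec:growth}). Consider the mixed second difference of $\mu$ under a slight motion of two vertices of a small simplex. It only involves half-spaces whose normals lie close to a great subsphere. This allows us to place $N$ congruent copies of the configuration on a polytope with $O(N)$ flags, so (G) forces the difference to be negligible. An induction over the links of faces then gives continuity on simplices. We use an ultrapower to keep track of the different scales.

One-sided bounds are treated in Section \ref{sec:onesided}. On the sphere, polarity turns a lower bound into an upper bound. In $\R^n$ we follow the idea from \cite{KnE} of averaging a representation of a valuation of degree one. Our representation comes from the extension theorem for positive functionals, and its regularity is deduced from polytopes of dimension at most four.

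\section{Preliminaries}

\subsection{Polytopes in space forms}
We realize $X$ in $\R^{n+1}$ as the unit sphere, an affine hyperplane, or a sheet of the hyperboloid. Flats, closed half-spaces and polytopes are the traces of linear subspaces, closed linear half-spaces and pointed polyhedral cones. The \emph{chart} centered at $o\in X$ is the central projection to the tangent space at $o$, defined on an open hemisphere if $X=\S^n$. It maps polytopes to Euclidean polytopes, isometries to projective maps, and the stabilizer of $o$ to $\Or(n)$. We write $P\vee Q$ and $[x_0,\dots,x_k]$ for convex hulls. In Euclidean space, $h_P$ is the support function and $N(P,F)$ the normal cone at a face $F$.

\begin{lemma}\label{lem:flags}
There is $C=C(n)$ such that $\fl(P\cap H)\le C\fl(P)$ for every half-space $H$, and $\fl(P\vee Q)\le C\fl(P)\fl(Q)$ if the linear spans of $P$ and $Q$ meet only in $0$.
\end{lemma}
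\begin{proof}
Assign to each member of a flag of $P\cap H$ the smallest face of $P$ containing it. The flag is determined by the resulting chain and by the number of its members in $\partial H$, and every chain is part of a flag. A flag of $P\vee Q$ is a shuffle of flags of $P$ and $Q$.
\end{proof}

We always assume that $\omega$ is increasing, which is no restriction.

\subsection{Valuations on $\calP(X)$}
For a polytope $P$, let $\hs{P}$ be the function on closed half-spaces that equals $1$ at $H$ if $P\subset H$, and $0$ otherwise. Note that $\hs{P\vee Q}=\hs{P}\hs{Q}$.

\begin{lemma}\label{lem:relations}
Let $\mu$ be a valuation, let $P_1,\dots,P_m$ lie in a common chart, and let $a_i\in\mathbb Z$. Then $\sum a_i\mu(P_i)=0$ in each of the following cases:
\begin{enumerate}
\item $\sum a_i1_{P_i}=0$;
\item $\sum a_i\hs{P_i}=0$;
\item $\mu$ is simple and $\sum a_i1_{P_i}$ vanishes outside finitely many hyperplanes.
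\end{enumerate}
\end{lemma}
\begin{proof}
Case (1) is the inclusion-exclusion principle in Groemer's form, see \cite[Section 6.2]{Sch14}, and (3) follows from it. The function $\hs{P}$ is the indicator function of the polar of the cone over $P$. Polarity preserves linear relations between indicator functions \cite[Theorem IV.1.5]{Bar}, so (2) implies (1).
\end{proof}

We also use McMullen's theorem \cite{McM}: for a translation invariant valuation on $\calP(\R^n)$, the value $\mu(sP+tQ)$ is a polynomial in the integers $s,t\ge0$. In particular, $\mu$ is Minkowski additive if it is homogeneous of degree one. The next lemma is classical, compare \cite[Proposition 8.3.1]{KR} and \cite{LoO}.

\begin{lemma}\label{lem:reflection}
A simple invariant valuation is invariant under all isometries.
\end{lemma}
\begin{proof}
Let $z$ be the center of the inscribed ball of a simplex, $p_i$ its point of contact with the facet $F_i$, and $F_{ij}=F_i\cap F_j$. The simplex is dissected into the simplices $[z,p_i]\vee F_{ij}$, $i\ne j$. The pieces indexed by $(i,j)$ and $(j,i)$ are mirror images of each other. Hence the mirror image of the simplex is dissected into properly congruent pieces.
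\end{proof}

\subsection{The cocycle of a simple valuation}
Let $U$ be a convex set in a chart. A tuple in $U^{n+1}$ is \emph{degenerate} if it lies in a hyperplane. By a \emph{cocycle} we mean an alternating function $c:U^{n+1}\to\R$ that vanishes on degenerate tuples and satisfies
\begin{equation}\label{eq:cocycle}
\sum_{i=0}^{n+1}(-1)^ic(x_0,\dots,\widehat{x_i},\dots,x_{n+1})=0.
\end{equation}
Given a simple valuation $\mu$, put $c(x_0,\dots,x_n)=\pm\mu([x_0,\dots,x_n])$, with the sign given by the orientation of the tuple. The signed indicator functions satisfy \eqref{eq:cocycle} outside finitely many hyperplanes, so $c$ is a cocycle. If $\mu$ is invariant, then $c$ is preserved by proper isometries and changes sign under reflections, by Lemma \ref{lem:reflection}.

The following decomposition goes back to Schl\"afli in the case of orthogonal projections; see \cite{LoO} for its history.

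\begin{lemma}\label{lem:flagformula}
Let $c$ be a cocycle and let $(v_0,\dots,v_n)$ be nondegenerate. For $\emptyset\ne I\subset\{0,\dots,n\}$, let $L_I$ be the flat spanned by the $v_i$, $i\in I$, and choose any $x_I\in L_I\cap U$. Then
\begin{equation}\label{eq:flag}
c(v_0,\dots,v_n)=\sum_{\pi}\sgn(\pi)\,c(x_{I_0},\dots,x_{I_n}),\qquad I_k=\{\pi(0),\dots,\pi(k)\},
\end{equation}
where $\pi$ runs over the permutations of $\{0,\dots,n\}$.
\end{lemma}
\begin{proof}
Suppose that a tuple consists of the $v_i$, $i\in I$, and of points $x_J$ inserted earlier. Apply \eqref{eq:cocycle} with the additional point $x_I$. A term that omits some $x_J$ contains $|I|+1$ points of $L_I$ and vanishes. Thus the value of the tuple is the sum of the values obtained by replacing one $v_i$ by $x_I$. Start with $I=\{0,\dots,n\}$ and iterate.
\end{proof}

\section{Measurable valuations}\label{sec:meas}

\begin{theorem}\label{thm:meas}
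Let $\mu$ be a simple invariant valuation whose cocycle is Lebesgue measurable on $B^{n+1}$ for some ball $B$. Then $\mu$ is a multiple of the volume.
\end{theorem}
\begin{proof}
By invariance, $c$ is measurable on the set of tuples of diameter less than $10r$, for some small $r>0$. We only use such tuples. Fix flats $\{p\}=L_0\subset\dots\subset L_n=X$ with $\dim L_k=k$, and let $G$ be the isometry group. By Gram--Schmidt orthogonalization, the map
\[
G\times L_1\times\dots\times L_n\to X^{n+1},\qquad(g,x_1,\dots,x_n)\mapsto(gp,gx_1,\dots,gx_n)
\]
is a local diffeomorphism over the nondegenerate tuples. By Fubini's theorem, $c(p,\cdot)$ is therefore measurable on the slice $L_1\times\dots\times L_n$, and every $G$-invariant null set meets this slice in a null set.

We first show that $c$ is bounded on tuples $v$ of diameter at most $r$. In Lemma \ref{lem:flagformula}, choose the $x_I$ independently and uniformly from $L_I\cap B(v_{\min I},r)$. For each $\pi$, the law of $(x_{I_1},\dots,x_{I_n})$ is at most a fixed multiple of the uniform law on $\prod_k(L_{I_k}\cap B(v_{\pi(0)},2r))$. As $G$ is transitive on flags of flats, there is $M$, independent of $v$ and $\pi$, such that the term indexed by $\pi$ exceeds $M$ in absolute value with probability less than $1/(n+1)!$. For some choice of the $x_I$ no term exceeds $M$, and so $|c(v)|\le(n+1)!\,M$.

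Next, let $\rho(x,y)$ be a smooth kernel that depends only on $d(x,y)$, vanishes unless $d(x,y)$ is much smaller than $r$, and has integral one in $y$. By \eqref{eq:cocycle},
\[
c(y,x_1,\dots,x_n)-c(x_0,\dots,x_n)=\sum_{j=1}^n\pm c(y,x_0,\dots,\widehat{x_j},\dots,x_n).
\]
As a function of $y$, the $j$th term is odd under the reflection in a hyperplane through the $x_i$, $i\ne j$. This reflection preserves $\rho(x_0,\cdot)$. Hence
\[
c(x_0,\dots,x_n)=\int c(y,x_1,\dots,x_n)\rho(x_0,y)\,dy
\]
for almost all small tuples, and likewise in the other variables. Applying these identities in turn, we see that $c$ agrees almost everywhere on small tuples with the smooth function
\[
\tilde c(x)=\int c(y)\prod_{i=0}^n\rho(x_i,y_i)\,dy .
\]
This function is alternating, transforms under $G$ like $c$, and satisfies \eqref{eq:cocycle} by continuity. It vanishes on degenerate tuples, since these are fixed by a reflection. So $c-\tilde c$ is a cocycle that vanishes outside an invariant null set. Formula \eqref{eq:flag} with randomly chosen $x_I$ shows that $c=\tilde c$ on all sufficiently small tuples.

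In a chart, $c(x,x+y_1,\dots,x+y_n)$ is thus smooth and alternating in the $y_i$, and it vanishes if some $y_i=0$. By Taylor's formula it equals $f(x)\det(y_1,\dots,y_n)+O(|y|^{n+1})$ locally uniformly, with $f$ smooth. Dissecting a simplex $\Delta$ into $m^n$ simplices of diameter $O(1/m)$ and letting $m\to\infty$, we obtain $\mu(\Delta)=n!\int_\Delta f$. So $\mu$ is locally a measure with a continuous density. By invariance, its density with respect to the volume is constant.
\end{proof}

\section{Valuations of sublinear growth}\label{sec:growth}

\subsection{Valuations on infinitesimal polytopes}
Let $\F$ be the ultrapower of $\R$ with respect to a free ultrafilter on $\mathbb N$, see \cite{Gol}. We write $x\approx y$ if $x$ and $y$ are infinitesimally close, $\st$ for the standard part, and $\mon(o)$ for the set of points $x\approx o$. A polytope over $\F$ is the convex hull of finitely many points, so it is represented by a sequence of real polytopes with a bounded number of vertices. Statements of elementary geometry about a fixed number of points remain valid over $\F$. All integers below are ordinary integers.

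\begin{definition}
Let $o$ be a point of a $k$-dimensional space form, $k\ge1$. A \emph{germ} at $o$ is a real valued function $\nu$ on the polytopes over $\F$ contained in $\mon(o)$, with the following properties:
\begin{enumerate}
\item $\sum a_i\nu(P_i)=0$ if $\sum a_i1_{P_i}$ vanishes outside finitely many hyperplanes;
\item $\nu$ is invariant under all isometries over $\F$ that preserve $\mon(o)$;
\item $\nu$ is bounded on simplices.
\end{enumerate}
It is \emph{sublinear} if $|\nu(P)|\le\omega(\fl(P))$ for all $P$, where $\omega(N)/N\to0$.
\end{definition}

Lemmas \ref{lem:relations} and \ref{lem:flagformula} apply to germs. We work in a \emph{magnified chart}, which is the chart centered at $o$ dilated by $1/R$ for an infinitesimal $R>0$. All its finite points belong to $\mon(o)$, and the curvature becomes $0$ or $\pm R^2$. For finite $a$, let $\tau_a$ be the transvection along a geodesic that takes $0$ to $a$. It is a projective map whose matrix is infinitesimally close to that of the translation by $a$. Hence $\tau_ax\approx x+a$ for finite $x$, and $\tau_a$ changes the unit normal of a hyperplane through a finite point only infinitesimally.

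The following lemma is the only place where sublinearity is used.

\begin{lemma}\label{lem:copies}
Let $\nu$ be a sublinear germ, $k\ge2$, and let $P_1,\dots,P_m$ be polytopes with finite vertices in a magnified chart. Put $\alpha=\sum a_i\hs{P_i}$. Assume that there is a real $\delta>0$ such that $\alpha(H)\ne0$ only if the outer unit normal $u$ of $H$ satisfies $u_2\approx0$ and $u_1\ge\delta$. Then $\sum a_i\nu(P_i)=0$.
\end{lemma}
\begin{proof}
Evaluating $\alpha$ on a suitable half-space that contains all $P_i$ gives $\sum a_i=0$. Choose a real $s$ such that the $P_i$ lie in $B(0,s-1)$. Fix $N\ge3$, let $\rho$ be the rotation by $2\pi/N$ in the $(e_1,e_2)$-plane, and let $T$ be a large real number, to be chosen in terms of $N$. We replace $P_i$ by $\tau_{Te_1}P_i\subset B(Te_1,s)$. This preserves $\nu(P_i)$, and also the assumption on $\alpha$ if we halve $\delta$. Put $b=(k+1)s/\delta$ and
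\[
D=Q\times[-s,s]^{k-2},
\]
where $Q$ is the regular $N$-gon centered at $0$ with edge normals $\rho^je_1$ and inradius $T-b$. We claim:
\begin{itemize}
\item[(i)] if $\alpha(H)\ne0$, then $D\subset H$;
\item[(ii)] a half-space containing $D$ contains all but at most one of the $N$ balls $\rho^jB(Te_1,s)$.
\end{itemize}
For (i), write $H=\{x:u\cdot x\le t\}$. As $H$ contains some $P_i$, we have $t\ge Tu_1-s$. On the other hand,
\[
h_D(u)\approx(T-b)u_1+s\sum_{l\ge3}|u_l|\le Tu_1-3s.
\]
For (ii), note that each ball lies in the product of a disc with $[-s,s]^{k-2}$, so it suffices to consider the planar case. After scaling by $1/T$, the discs converge to the edge midpoints of a regular $N$-gon as $T\to\infty$. For large $T$, every segment joining two different discs therefore meets $Q$, and (ii) follows.

Let $K_i$ be the convex hull of $D$ and the polytopes $\rho^jP_i$, $0\le j<N$. By (ii),
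\[
\hs{K_i}=\hs{D}\prod_j\hs{\rho^jP_i}=\hs{D}\Big(1-\sum_j\big(1-\hs{\rho^jP_i}\big)\Big).
\]
Using $\sum a_i=0$ and (i), we get $\sum_ia_i\hs{K_i}=\sum_j\sum_ia_i\hs{\rho^jP_i}$. Hence
\begin{equation}\label{eq:copies}
N\sum_ia_i\nu(P_i)=\sum_ia_i\nu(K_i).
\end{equation}

It remains to count flags. The polytope $K_i$ is the convex hull of at most $q$ orbits of $\rho$, with $q$ independent of $N$, and the orbits are regular $N$-gons in parallel planes. At most $2^q$ faces are $\rho$-invariant. Any other face is exposed by a vector $u$ with $(u_1,u_2)\ne0$. Its vertices are among the at most $2q$ points that maximize $u$ on one of the orbits. These points depend only on the position of $(u_1,u_2)$ in a planar fan with at most $qN$ rays. So there are $O(N)$ such faces, each with at most $2q$ vertices. A flag of $K_i$ consists of a flag of one of these faces followed by invariant faces. Thus $\fl(K_i)=O(N)$, and the claim follows from \eqref{eq:copies} as $N\to\infty$.
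\end{proof}

In dimension two a lower bound can be used instead. We call a triangle \emph{flat} if one of its angles is infinitesimally close to $\pi$.

\begin{lemma}\label{lem:flat}
If $k=2$, a germ that is bounded from below vanishes on flat triangles.
\end{lemma}
\begin{proof}
Let $T$ be a right triangle with an infinitesimal angle at the vertex $z$. Repeated reflection in lines through $z$ gives $2N$ copies of $T$ that form a convex polygon $F$. It is bounded by two radii and $N+1$ tangents of a circle around $z$. So $2N\nu(T)=\nu(F)$ is bounded from below, and $\nu(T)\ge0$. An altitude cuts any flat triangle into two such right triangles, so $\nu\ge0$ on flat triangles.

The polygon $F$ arises from the quadrilateral bounded by the two radii and the two outer tangents by successively cutting off flat triangles. Hence $2N\nu(T)$ is at most the value of this quadrilateral, which is bounded independently of $N$. Thus $\nu(T)=0$, and the claim follows.
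\end{proof}

\begin{proposition}\label{prop:germ}
A germ $\nu$ vanishes identically if it is sublinear, if $k=1$, or if $k=2$ and $\nu$ is bounded from below.
\end{proposition}
\begin{proof}
Fix a magnified chart and a nondegenerate simplex $\Delta=[v_0,\dots,v_k]$ with real vertices in this chart. For $x_i\approx v_i$, with $\approx$ now referring to the magnified chart, put $F(x_0,\dots,x_k)=\nu([x_0,\dots,x_k])$.

\emph{Step 1: mixed differences vanish.} We show that the mixed second difference of $F$ in two variables, say for $x_0\approx x_0'$ and $x_1\approx x_1'$, is zero. It is the value of $\nu$ on the combination of four simplices given by
\[
\alpha=(\hs{x_0}-\hs{x_0'})(\hs{x_1}-\hs{x_1'})\prod_{i\ge2}\hs{x_i}.
\]
If $\alpha(H)\ne0$, then the standard part of $H$ supports $\Delta$ along the edge $[v_0,v_1]$. For $k=1$ this is impossible, so $\alpha=0$. For $k\ge2$, the normal cone at this edge is a pointed cone in $(v_0-v_1)^\perp$. If $\nu$ is sublinear, Lemma \ref{lem:copies} therefore applies after a rotation. In the remaining case $k=2$, identity \eqref{eq:cocycle} shows that the mixed difference of $c(x_0,x_1,z)$ in $x_0,x_1$ does not depend on $z$. If $z$ is the midpoint of $[v_0,v_1]$, all four triangles are flat or degenerate, and Lemma \ref{lem:flat} applies.

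\emph{Step 2: $F$ is constant.} By Step 1, $F=\sum_if_i(x_i)$ with bounded functions $f_i$. Let $g$ be an isometry with $gx\approx x$ for all finite $x$. Then $\sum_i(f_i(gx_i)-f_i(x_i))=0$ for all choices of the $x_i$, so each summand is a constant $\gamma_i$. Iteration gives $f_i(g^mx_i)=f_i(x_i)+m\gamma_i$, and boundedness forces $\gamma_i=0$. Taking $g=\tau_x\tau_{v_i}^{-1}$ for $x\approx v_i$ shows that $f_i$ is constant.

\emph{Step 3: $F=0$.} For real $a$, Step 2 gives $\nu(\Delta+a)=\nu(\tau_a\Delta)=\nu(\Delta)$. The restriction of $\nu$ to the real polytopes of the magnified chart is thus a translation invariant valuation. By McMullen's theorem, $m\mapsto\nu(m\Delta)$ is a polynomial. It is bounded and vanishes at $0$, so $\nu(\Delta)=0$.

\emph{Step 4: arbitrary simplices.} Given any full dimensional simplex in $\mon(o)$, choose $R$ so that its vertices are finite. The standard parts of the finite points of each flat $L_I$ in Lemma \ref{lem:flagformula} form a real flat $\st L_I$ of the same dimension. Choose finite points $x_I\in L_I$ with $\st x_I\notin\st L_J$ for all nonempty $J\subsetneq I$. Every tuple on the right hand side of \eqref{eq:flag} then has a nondegenerate standard part, so all terms vanish by Step 3.
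\end{proof}

\subsection{Continuity on simplices}

\begin{theorem}\label{thm:growth}
A simple invariant valuation $\mu$ is a multiple of the volume in each of the following cases:
\begin{itemize}
\item[(a)] $\mu$ satisfies \textup{(G)};
\item[(b)] $X=\R^3$, and $\mu$ is homogeneous of degree one, satisfies \textup{(L)}, and is bounded on the simplices in $B$.
\end{itemize}
\end{theorem}
\begin{proof}
For a polytope over $\F$ represented by polytopes $P_j\subset B$, let $\nu(P)$ be the limit of the bounded sequence $\mu(P_j)$ along the ultrafilter. Its cocycle extends $c$ and is denoted by the same letter. We prove the following by downward induction on $k=n,\dots,1$:
\begin{itemize}
\item[($*_k$)] $c(x_0,\dots,x_k,w_1,\dots,w_{n-k})=0$ if all $x_i\approx p$, and $p,\st w_1,\dots,\st w_{n-k}$ are affinely independent real points in the interior of $B$.
\end{itemize}
For $k=n$, this follows from Proposition \ref{prop:germ} in case (a), and from homogeneity in case (b).

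Let $k<n$, fix $p$ and $w=(w_1,\dots,w_{n-k})$, and let $L$ be the flat spanned by $w$. The $(n-k)$-dimensional half-flats bounded by $L$ form a sphere $\S^k$ over $\F$. The isometries fixing $L$ pointwise act on it as the full orthogonal group. Let $\pi(x)\in\S^k$ be the half-flat through $x\notin L$. This map is induced by the linear projection along the span of $w$.

For $x_i\approx p$, the value $c(x_0,\dots,x_k,w)$ depends only on the points $\pi(x_i)$. Indeed, let $x_0'\approx p$ with $\pi(x_0')=\pi(x_0)$, and apply \eqref{eq:cocycle} to $(x_0',x_0,\dots,x_k,w)$. The terms that omit one of $x_1,\dots,x_k$ are degenerate. Those that omit some $w_j$ vanish by $(*_{k+1})$. The two remaining terms are therefore equal.

Let $E$ be the $k$-flat through $p$ orthogonal to the half-flat $\pi(p)$. The distance from $p$ to $L$ is not infinitesimal, so $\pi$ restricts to a projective bijection from $E\cap\mon(p)$ onto $\mon(\pi(p))$. Denote its inverse by $s$, and put
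\[
\phi(Q)=\nu\big(s(Q)\vee[w_1,\dots,w_{n-k}]\big)\qquad\text{for polytopes }Q\subset\mon(\pi(p)).
\]
This function has properties (1) and (3) of a germ. An isometry $g$ of $\S^k$ that preserves $\mon(\pi(p))$ comes from an isometry of $X$ that fixes $w$ and preserves $\mon(p)$. The points $gs(y)$ and $s(gy)$ have the same image under $\pi$. By the previous paragraph, $\phi(gQ)=\phi(Q)$ for simplices, and hence for all $Q$. So $\phi$ is a germ. In case (a) it is sublinear by Lemma \ref{lem:flags}. In case (b) it is bounded from below and $k\le2$. Proposition \ref{prop:germ} gives $\phi=0$, which proves $(*_k)$.

Finally, let $v$ be a nondegenerate real tuple in the interior of $B$, and let $x_i\approx v_i$. Replace the $x_i$ by the $v_i$ one at a time. By \eqref{eq:cocycle}, each replacement changes $c$ by a sum of terms that vanish by $(*_1)$. Thus $c(x)=c(v)$. Since $x$ may be represented by any sequence converging to $v$, the real cocycle is continuous at $v$. It is therefore measurable, and Theorem \ref{thm:meas} applies.
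\end{proof}

\section{One-sided bounds}\label{sec:onesided}

\subsection{The sphere}

\begin{theorem}\label{thm:sphere}
A simple invariant valuation on $\calP(\S^n)$ that satisfies \textup{(G$_-$)} is a multiple of the volume.
\end{theorem}
\begin{proof}
We use induction on $n$. Cut $\S^n$ into finitely many simplices congruent to subsets of $B$. Lemma \ref{lem:flags} then shows that (G$_-$) holds for all polytopes, with a different $\omega$. We regard $\mu$ as a function of pointed cones in $\R^{n+1}$ and extend it to all polyhedral cones by dissection. Subtracting a multiple of the volume, we may assume that it vanishes on orthants, so $\mu(\R^{n+1})=0$.

Let $E\ne\{0\}$ be a proper subspace, and let $C\subset E$ and $D\subset E^\perp$ be pointed polyhedral cones. As a function of either cone, $\mu(C+D)$ is a simple invariant valuation that satisfies (G$_-$). By induction, or by symmetry if the subspace is a line, $\mu(C+D)$ is a constant multiple of the product of the solid angles of $C$ and $D$. It vanishes for orthants, so it vanishes identically.

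Now let $C\subset\R^{n+1}$ be a full dimensional pointed polyhedral cone. The nearest point map dissects $\R^{n+1}$ into the orthogonal sums $F+N(C,F)$, where $F$ runs over the faces of $C$. Only $F=C$ and $F=\{0\}$ contribute, and we obtain
\[
\mu(C)=-\mu(C^\circ)\le\omega(\fl(C^\circ))=\omega(\fl(C)).
\]
So $\mu$ satisfies (G), and Theorem \ref{thm:growth} applies.
\end{proof}

\subsection{Euclidean space}
In the next two lemmas, $n\ge2$ and $\lambda:\calP(\R^n)\to[0,\infty)$ is Minkowski additive, homogeneous of degree one, and equal to $V_1$ on lower dimensional polytopes. For a line $\ell$ through $0$, let $\mathcal S_\ell$ be the span of the indicator functions of polyhedral cones in $\ell^\perp$, modulo functions that vanish almost everywhere. For an edge $e$, let $|e|$ be its length and $\ell(e)$ its direction.

\begin{lemma}\label{lem:rep}
There are positive linear functionals $m_\ell$ on $\mathcal S_\ell$ with $m_\ell(1)=1$ such that, writing $m_\ell(C)$ for $m_\ell(1_C)$,
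\begin{equation}\label{eq:rep}
\lambda(P)=\sum_{e\text{ edge of }P}|e|\,m_{\ell(e)}(N(P,e))\qquad\text{for all }P\in\calP(\R^n).
\end{equation}
\end{lemma}
\begin{proof}
Define $\kappa(P)\in\bigoplus_\ell\mathcal S_\ell$ by $\kappa_\ell(P)=\sum_{\ell(e)=\ell}|e|\,1_{N(P,e)}$. This is the jump of the normal derivative of $h_P$ across $\ell^\perp$, so $\kappa$ is Minkowski linear. If $\kappa(P)\ge\kappa(Q)$, the piecewise linear function $h_P-h_Q$ is convex across every wall, and hence convex. Then $P=Q+Z$ for a polytope $Z$, and $\lambda(P)\ge\lambda(Q)$. Thus $\kappa(P)-\kappa(Q)\mapsto\lambda(P)-\lambda(Q)$ is a well defined positive functional on a subspace of $\bigoplus_\ell\mathcal S_\ell$. Every element of the direct sum is dominated by $\kappa(Z)$ for some zonotope $Z$. By the extension theorem of M.~Riesz, the functional extends to a positive functional on the whole space. Evaluating it on unit segments gives $m_\ell(1)=1$.
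\end{proof}

Continuous functions on the unit sphere of $\ell^\perp$ are uniform limits of polyhedral step functions. Hence $m_\ell$ determines a Borel probability measure $\bar m_\ell$ on this sphere. Identifying cones with their traces on the sphere, we have
\begin{equation}\label{eq:sandwich}
\bar m_\ell(\inter C)\le m_\ell(C)\le\bar m_\ell(C)
\end{equation}
for every closed polyhedral cone $C\subset\ell^\perp$, where the interior is taken in $\ell^\perp$.

\begin{lemma}\label{lem:cont}
If $n\ge5$, then $\bar m_\ell$ depends weakly continuously on $\ell$.
\end{lemma}
\begin{proof}
Write $\R^n=\R\times\R^{n-1}$, and let $\ell_d$ be the line spanned by $(1,d)$. It suffices to prove continuity at $d=0$. We identify $\ell_d^\perp$ with $\R^{n-1}$ by projection and write $m_d=m_{\ell_d}$. Let $m^*$ be a weak limit of $\bar m_d$ along a sequence $d\to0$, $d\ne0$.

Fix linearly independent $a,b\in\R^{n-1}$ and $M>0$. Put
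\begin{gather*}
W=\{u:a\cdot u\ge0,\ b\cdot u\ge0\},\qquad\psi(u)=\max\big(0,\min(a\cdot u,b\cdot u)\big),\\
f_d(u)=\max\big(-M|d|\psi(u),\ \min(d\cdot u,\,M|d|\psi(u))\big).
\end{gather*}
Then $f_d=0$ outside $W$, and $f_d(u)=d\cdot u$ on the polyhedral cone $W_M=\{u:M\psi(u)\ge\|u\|_1\}$. Differences of support functions are closed under maxima and minima, because
\[
\max(h_A-h_{A'},h_C-h_{C'})=h_{(A+C')\vee(C+A')}-h_{A'+C'}.
\]
Hence $f_d=h_{A_1}-h_{A_0}$ for polytopes $A_0,A_1$ that lie in the span of $a,b,d$ and within distance $O(|d|)$ of $0$. The polytope
\[
P_d=(\{0\}\times A_0)\vee(\{1\}\times A_1)
\]
has dimension at most $4<n$ and converges to a unit segment. So $\lambda(P_d)=V_1(P_d)\to1$.

For generic $u\in\R^{n-1}$, the vector $(-f_d(u),u)$ exposes an edge of $P_d$ with edge vector $(1,\nabla f_d(u))$, whose length is at least one. All terms in \eqref{eq:rep} are nonnegative. Keeping only the directions $\ell_d$ and $\ell_0$, we get
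\[
\lambda(P_d)\ge m_d(W_M)+1-m_0(W).
\]
Together with \eqref{eq:sandwich}, this gives $m^*(\inter W_M)\le\bar m_0(W)$. Letting $M\to\infty$, we obtain $m^*(\inter W)\le\bar m_0(W)$.

For almost all $a$ and $b$, the hyperplanes $a^\perp$ and $b^\perp$ are null for both measures. Applying the inequality to the four pairs $(\pm a,\pm b)$ then yields $m^*(W)=\bar m_0(W)$. Fix such an $a$. In the charts centered at $\pm a/|a|$, the two measures agree on almost all half-spaces. They are therefore equal by the Cram\'er--Wold theorem.
\end{proof}

\begin{theorem}\label{thm:euclid}
A simple invariant valuation on $\calP(\R^n)$ that satisfies \textup{(L)} is a multiple of the volume.
\end{theorem}
\begin{proof}
We use induction on $n$. By dissection, $\mu$ is bounded from below on the polytopes in any bounded set. The complement of a simplex in a cube can be dissected into at most $n+1$ polytopes, so $\mu$ is also bounded from above on the simplices in any bounded set. Subtracting a multiple of the volume, we may assume that $\mu([0,1]^n)=0$. We have to show that $\mu=0$.

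The first reduction is the one in Hadwiger's proof. By the induction hypothesis, applied to each factor, $\mu$ vanishes on orthogonal products of two polytopes of positive dimension. Let $O=\{x:1\ge x_1/a_1\ge\dots\ge x_n/a_n\ge0\}$ be an orthoscheme and $s,t>0$. The hyperplanes $x_i=sa_i$ dissect $(s+t)O$ into translates of $sO$ and $tO$ and into orthogonal products. So $t\mapsto\mu(tO)$ is additive and locally bounded, and hence linear. Formula \eqref{eq:flag}, with $x_I$ the orthogonal projection of a fixed point to $L_I$, writes any simplex as a signed sum of orthoschemes. Thus $\mu$ is homogeneous of degree one, and therefore Minkowski additive.

For $n=1$ this completes the proof, and for $n=3$ we apply Theorem \ref{thm:growth}(b). For even $n$ we use Shephard's relation \cite{She}
\[
\sum_{F}(-1)^{\dim F}h_F=-h_{-P},
\]
where $F$ runs over the nonempty faces of $P$. As $\mu$ is simple and Minkowski additive, it gives $\mu(P)=-\mu(-P)=-\mu(P)$.

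Let $n\ge5$. By (L) and homogeneity, $\mu(P)\ge-C\diam P\ge-CV_1(P)$ for some $C>0$. So Lemmas \ref{lem:rep} and \ref{lem:cont} apply to $\lambda=V_1+\mu/C$. For $g\in\SO(n)$ we have $\lambda(gP)=\lambda(P)$, and hence
\[
\sum_e|e|\,\bar m_{g\ell(e)}(g\inter N(P,e))\le\lambda(P)\le\sum_e|e|\,\bar m_{g\ell(e)}(gN(P,e)).
\]
By Lemma \ref{lem:cont}, both bounds are semicontinuous in $g$, so we may integrate over $\SO(n)$. The average of the measures $g^{-1}\bar m_{g\ell}$ is invariant under $\SO(\ell^\perp)$, so it is the uniform probability measure. Both averages therefore equal $\sum_e|e|\gamma(P,e)=V_1(P)$, where $\gamma$ denotes the external angle. Thus $\lambda=V_1$ and $\mu=0$.
\end{proof}

\section{Isometry invariant valuations on space forms}

\subsection{Characterization of the intrinsic volumes}
It remains to relate (O) to the other conditions.

\begin{lemma}\label{lem:open}
If $n\ge2$, an invariant valuation that satisfies \textup{(O)} is bounded on the polytopes contained in some ball.
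\end{lemma}
\begin{proof}
Let $|\mu|\le C$ on an open set $\mathcal O$ containing the polytope $K$. Choose a point $o\notin K$ and a ball $U$ around $o$ such that $K\cup U$ lies in a chart and $K\vee Q\in\mathcal O$ for all polytopes $Q\subset U$. In this chart, $K$ lies in the interior of a pointed polyhedral cone with apex $o$. Let $M\subset U$ be a cross section of this cone that separates $o$ from $K$. If $B\subset U$ is a small ball around $o$, every segment from $B$ to $K$ meets $M$. So a half-space that contains $M$ but not $B$ contains $K$.

Some half-space with $o$ on its boundary contains $M$ in its interior. By compactness, after shrinking $B$, there are rotations $g_1,\dots,g_m$ about $o$ such that every half-space whose boundary meets $B$ contains some $g_iM$. For a polytope $Q\subset B$, put $\alpha=\hs{Q}-\hs{o}$. Then $\alpha\prod_i(1-\hs{g_iM})=0$. Writing $M_I$ for the convex hull of the $g_iM$ with $i\in I$, we obtain
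\[
\alpha=\sum_{I\ne\emptyset}(-1)^{|I|-1}\alpha\hs{M_I},\qquad\text{and}\qquad\alpha\hs{M_I}=\alpha\hs{M_I}\hs{g_iK}\quad\text{for }i\in I.
\]
The last product is the difference of the functions associated with two polytopes in $g_i\mathcal O$. Applying Lemma \ref{lem:relations} to each of these relations gives $|\mu(Q)-\mu(\{o\})|\le2^{m+1}C$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
For $n\ge2$, condition (O) implies (G) by Lemma \ref{lem:open}. For $n=1$, the difference between the values of $\mu$ on a segment and on a point is an additive function of the length. Under (O) it is bounded on an interval, and hence linear.

Each of (M), (G), (G$_-$), (L) is inherited by the restriction to a hyperplane, and is preserved when we add a linear combination of intrinsic volumes. By induction on $n$, we may subtract a linear combination of $V_0,\dots,V_{n-1}$ so that $\mu$ vanishes on the polytopes in one hyperplane. For $n=1$ this only requires subtracting a multiple of $V_0$. By invariance, $\mu$ is now simple. It is then a multiple of $V_n$ by Theorem \ref{thm:meas}, \ref{thm:growth}, \ref{thm:sphere} or \ref{thm:euclid}, according to the condition that is assumed.
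\end{proof}

\subsection{Valuations of linear growth}
The link between scissors congruence in dimension three and the dilogarithm is classical, as is the use of automorphisms of $\C$ to twist the latter; see \cite{DS,Dup,Gon}. We need a version with a uniform bound, which we construct directly.

Let $W$ be the space of complex $2\times2$ matrices with the quadratic form $\det$. Its real subspaces of quaternionic and of Hermitian matrices contain $\S^3$ and $\Hy^3$, respectively, as submanifolds of $\{\det=1\}$. The quadric $\calQ\subset\mathbb P(W)$ of matrices $\xi\eta^T$ is $\mathbb P^1\times\mathbb P^1$. The group $\SO(W)$ acts on it by pairs of M\"obius transformations, and the other elements of $\Or(W)$ also exchange the factors.

Let $D(\xi_0,\dots,\xi_3)$ be the oriented volume of the ideal hyperbolic tetrahedron with vertices $\xi_i\in\mathbb P^1(\C)$. It is bounded, alternating and M\"obius invariant, and satisfies \eqref{eq:cocycle}. For $x_i=(\xi_i,\eta_i)\in\calQ$, put
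\[
\beta(x_0,\dots,x_3)=D(\xi_0,\dots,\xi_3)-D(\eta_0,\dots,\eta_3).
\]
Then $\beta(gx)=\det(g)\beta(x)$ for $g\in\Or(W)$. For $p\in\mathbb P(W)\setminus\calQ$, let $x\mapsto x'$ be the reflection in $p^\perp$, and define
\[
A(p;x,y,z)=-\tfrac12\big(\beta(x,x',y',z')-\beta(x,y,y',z')+\beta(x,y,z,z')\big).
\]
This is a bounded function that transforms under $\Or(W)$ like $\beta$. Up to the factor $-\frac12$, it is $\beta$ composed with the usual prism operator between the identity and the reflection. Since the reflection changes the sign of $\beta$, the prism identity gives
\begin{equation}\label{eq:prism}
\sum_{i=0}^3(-1)^iA(p;x_0,\dots,\widehat{x_i},\dots,x_3)=\beta(x_0,\dots,x_3).
\end{equation}
Moreover, $A(p;x,y,z)=0$ in two cases. The first is that $p,x,y,z$ lie in a nondegenerate hyperplane, as they are then fixed by a reflection. The second is $y=x'$, since $\beta(x,x',z,z')=-\beta(x',x,z',z)=-\beta(x,x',z,z')$.

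\begin{lemma}\label{lem:Phi}
Let $p_0,\dots,p_3\in\mathbb P(W)$ be independent points such that every subspace $L_I$ spanned by some of them is nondegenerate. Choose $x_I\in\calQ\cap\mathbb P(L_I)$ for $|I|\ge2$. With the notation of \eqref{eq:flag}, the sum
\[
\Phi(p_0,\dots,p_3)=\sum_\pi\sgn(\pi)\,A(p_{\pi(0)};x_{I_1},x_{I_2},x_{I_3})
\]
does not depend on these choices. If the $p_i$ span a simplex $T$ in $\Hy^3$, then $|\Phi|=2\vol(T)$.
\end{lemma}
\begin{proof}
Replace a single $x_I$ by $y_I$. For each flag through $I$, apply \eqref{eq:prism} to its three points in $\calQ$ together with $y_I$. This expresses the change of the corresponding term by one value of $\beta$ and two values of $A$. The value of $\beta$ does not depend on $I_0$. A value of $A$ that omits $x_J$ for some $J\subsetneq I$ does not depend on $J$. Such terms cancel in pairs, because changing one member of a flag reverses $\sgn\pi$. A value of $A$ that omits $x_J$ for some $J\supsetneq I$ is zero. For $|I|=3$ this is the first case above. For $|I|=2$ it is the second, because the two points of $\calQ$ on the line $\mathbb P(L_I)$ are exchanged by the reflection.

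For a hyperbolic simplex, choose all $x_I$ in the ideal boundary $\{(\xi,\bar\xi)\}$ of $\Hy^3$. There $\beta$ is twice the oriented volume, and $x\mapsto x'$ is induced by the point reflection at $p$. Coning the three simplices of the prism to $p$, the lateral faces contribute no volume and the two bases contribute equally. So $A(p;x,y,z)$ is twice the oriented volume of $[p,x,y,z]$. The claim follows from \eqref{eq:flag} for the oriented volume on the closed Klein ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
First let $n=3$. Let $\sigma$ be a field automorphism of $\C$, acting on $W$ entrywise. The complex span of any flat $L$ of $X$ is nondegenerate, and so is its image under $\sigma$. For $\dim L\ge1$, fix a point $x(L)\in\calQ$ in this image. For three-dimensional $P$, put
\[
\mu_\sigma(P)=\sum_{F_0\subset F_1\subset F_2\subset P}\pm A\big(\sigma F_0;x(F_1),x(F_2),x(X)\big).
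\]
Here $x(F)$ refers to the flat spanned by the face $F$, and the sign is the orientation of the corresponding simplex of the barycentric subdivision. Put $\mu_\sigma(P)=0$ if $\dim P<3$. The signed sum of the flags of flats arises from $P$ by taking oriented boundaries three times, so it is additive under dissections. Hence $\mu_\sigma$ is a simple valuation, and clearly $|\mu_\sigma(P)|\le\sup|A|\cdot\fl(P)$.

On a positively oriented simplex, $\mu_\sigma$ equals $\Phi(\sigma p_0,\dots,\sigma p_3)$. If $g$ is an isometry of $X$, then $\sigma(g)\in\Or(W)$ has the same determinant. By Lemma \ref{lem:Phi}, $\mu_\sigma$ is therefore invariant under all isometries.

Choose simplices $\Delta_1,\Delta_2\subset X$ and $T_1,T_2\subset\Hy^3$ with $\vol\Delta_1/\vol\Delta_2\ne\vol T_1/\vol T_2$. Both real forms of $W$ have bases with entries in $\mathbb Q(i)$. After a small perturbation, we may thus assume that the $24$ affine coordinates in $\mathbb P(W)$ of the vertices of $\Delta_1,\Delta_2$ are algebraically independent, and likewise for $T_1,T_2$. Then some $\sigma$ maps the vertices of $\Delta_i$ to those of $T_i$ for $i=1,2$. Lemma \ref{lem:Phi} gives $|\mu_\sigma(\Delta_i)|=2\vol T_i$, so $\mu_\sigma$ is not a multiple of the volume. Being simple, it is not a linear combination of intrinsic volumes.

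For $n>3$, put $\mu(P)=\sum_F\gamma(P,F)\mu_\sigma(F)$, where $F$ runs over the three-dimensional faces and $\gamma$ is the external angle. This is a valuation. Indeed, for each three-dimensional flat $L$, the indicator function of the set of pairs $(x,u)$, where $x\in P\cap L$ and $u\perp L$ is an outer normal of $P$ at $x$, is additive in $P$. It agrees almost everywhere with the indicator function of $F\times N(P,F)$ if $P$ has a face $F$ spanning $L$, and vanishes almost everywhere otherwise. The valuation $\mu$ is isometry invariant, restricts to $\mu_\sigma$ on three-dimensional flats, and satisfies $|\mu(P)|\le\sup|A|\cdot\fl(P)$. Dividing by $\sup|A|$ completes the proof.
\end{proof}

\end{document}
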